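\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\psh}{\mathrm{PSH}}
\newcommand{\Amp}{\mathrm{Amp}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\Kc}{\mathcal K}

\title{A sharp smoothness criterion for complex Monge--Amp\`ere equations with prescribed singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of complex Monge--Amp\`ere equations with prescribed singularity type are smooth away from the singular locus when the type satisfies a growth condition of Osgood type. No control of the derivatives of the density near that locus is needed. The Osgood threshold is sharp: every growth function beyond it admits a counterexample on $\mathbb{CP}^1\times\mathbb{CP}^1$. The main tool is a maximum principle on the singular set of a local solution.
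\end{abstract}

\section{Introduction and main results}

Fix a connected compact K\"ahler manifold $(X,\omega)$ of dimension $n$ and a smooth closed real $(1,1)$-form $\theta$ with big cohomology class. As in \cite{DDL18}, we write $\theta_u=\theta+\ddbar u$, $\theta_u^n$ for the non-pluripolar Monge--Amp\`ere measure, and $[u]$ for the singularity type. The largest $\theta$-psh function below $\min(u,v)$ is $P_\theta(u,v)$. We call $\phi$ a \emph{model potential} if it equals $P_\theta[\phi]:=(\lim_{j}P_\theta(\phi+j,0))^*$.

Let $\phi$ be a model potential with small unbounded locus and $\int_X\theta_\phi^n>0$, and let $0\le f\in L^p$, $p>1$, be non-zero. Darvas, Di Nezza and Lu \cite[Theorem 1.4]{DDL18} solved
\begin{equation}\label{eq:MA}
\theta_u^n=e^{\lambda u}f\omega^n,\qquad [u]=[\phi],
\end{equation}
for $\lambda>0$, and for $\lambda=0$ when $\int_Xf\omega^n=\int_X\theta_\phi^n$. The solution is unique, up to a constant if $\lambda=0$. They removed the assumption on the unbounded locus in \cite{DDL21}. These results give no regularity beyond the boundedness of $u-\phi$. In \cite[\S1]{DDL18} it is suggested that, for smooth $f$, the solution has the regularity of $\phi$ up to second order off the singular locus. This paper addresses that question.

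For minimal singularities, smoothness on the ample locus was proved for big and nef classes in \cite{BEGZ10}. For general big classes, H\"older continuity was proved in \cite{DDGHKZ}, and smoothness was obtained recently by Guyett and Mc Gowan \cite{GM26}. They also allow singular densities, provided $\log f$ has a weighted Laplacian lower bound or, as in \cite{DL17}, is a suitable difference of quasi-psh functions. For other singularity types we mention \cite{PS14} on isolated algebraic singularities, \cite{Da23} on continuity of solutions, and \cite{RWN17} on the regularity of the envelopes themselves.

\paragraph{Smoothness for tame singularity types.}
The \emph{ample locus} $\Amp(\phi)$ consists of the points near which some $\psi\in\psh(X,\theta)$ is bounded, where $\psi$ is more singular than $\phi$ and $\theta_\psi\ge a\omega$ for some $a>0$. For minimal singularities this is the usual $\Amp(\theta)$.

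Let $\rho\le-1$ be a quasi-psh function with $e^\rho$ continuous, and put $Z=\{\rho=-\infty\}$. A \emph{growth function} is a continuous $L:[1,\infty)\to[1,\infty)$ with $L(s)/s$ non-decreasing. We say that $\phi$ is \emph{$L$-tame} with respect to $\rho$ if, for some constant $C$,
\begin{equation}\label{eq:tame}
\phi(y)\le\phi(x)+C\quad\text{whenever }x\notin Z\text{ and }d(x,y)\le e^{-L(-\rho(x))}.
\end{equation}
This depends only on $[\phi]$, and it forces $\phi$ to be locally bounded off $Z$. For example, suppose that $\rho$ has analytic singularities and $|\nabla\phi|\le C\,d(\cdot,Z)^{-N}$ off $Z$. Then $\phi$ is $L$-tame with $L$ linear.

\begin{theorem}\label{thm:main}
Let $\phi$ be a model potential with $\int_X\theta_\phi^n>0$ which is $L$-tame with respect to $\rho$. Assume that $X\setminus Z\subset\Amp(\phi)$ and that
\begin{equation}\label{eq:osgood}
\int_1^\infty\frac{ds}{L(s)}=\infty .
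\end{equation}
Let $f\in L^p$, $p>1$, be smooth and positive on $X\setminus Z$, and let $u$ solve \eqref{eq:MA} with $\lambda\ge0$. Then $u$ is smooth on $X\setminus Z$, and $\theta_u$ is a K\"ahler form there. The same holds for $\lambda<0$ if $e^{\lambda u}f\in L^p$.
\end{theorem}

In the following case all the hypotheses on $\phi$ can be verified.

\begin{coro}\label{cor:holder}
Let $\chi\le0$ be quasi-psh with $e^\chi$ H\"older continuous. Assume that $\phi_0:=P_\theta(\chi,0)$ has positive mass, and let $\phi=P_\theta[\phi_0]$. Then $\Amp(\phi_0)$ is Zariski open and non-empty. If $f\in L^p$ is smooth and positive outside a proper analytic set $Y$, then the solutions of \eqref{eq:MA} with $\lambda\ge0$ are smooth on $\Amp(\phi_0)\setminus Y$.
\end{coro}

This covers analytic singularities, and also non-analytic ones such as $\log(|z_1|^{\sqrt2}+|z_2|)$. For $\chi=0$ it gives the smoothness statement of \cite{GM26} without either condition on $\log f$. It also shows that the K\"ahler--Einstein metrics of \cite[Corollary 1.7]{DDL18} with these singularity types are smooth on a Zariski open set.

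\paragraph{Sharpness.}
One would like to remove tameness from Theorem \ref{thm:main}. This is impossible, and \eqref{eq:osgood} is the exact threshold.

\begin{theorem}\label{thm:sharp}
Let $X=\mathbb{CP}^1\times\mathbb{CP}^1$, let $\theta=\omega$ be the product Fubini--Study form, and let $\rho=\log\frac{|z_1|^2}{1+|z_1|^2}-1$.

\noindent(i) Let $L$ be any growth function with $\int_1^\infty ds/L(s)<\infty$. There are a model potential $\phi$ satisfying all the other hypotheses of Theorem \ref{thm:main} and a smooth $f>0$ on $X$ with the following property. The solution of \eqref{eq:MA} with $\lambda=0$ is not H\"older continuous at any point of $\{0<|z_1|<2,\ z_2=0\}$, although $\phi\equiv0$ on $\{|z_1|\ge1\}$.

\noindent(ii) There is a model potential $\phi$ of positive mass, locally bounded off $Z$ and with $X\setminus Z\subset\Amp(\phi)$, such that every $u\in[\phi]$ is discontinuous on a set of positive volume.
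\end{theorem}

By (i), the expectation of \cite{DDL18} is false as a local statement: $u$ can be singular where $\phi$ is smooth. Theorem \ref{thm:main} confirms it when the regularity of $\phi$ degenerates at a controlled rate near $Z$. We do not know whether H\"older continuity of $\phi$ on every compact subset of $X\setminus Z$, with no rate, is enough.

\paragraph{A maximum principle on the singular set.}
Put $\beta=\ddbar|z|^2$. On an open set $U\subset\mathbb C^n$ consider, in the Bedford--Taylor sense,
\begin{equation}\label{eq:local}
(\ddbar u)^n=F\beta^n,\qquad F=e^{\lambda u+h},\quad \lambda\in\mathbb R,\quad h\in C^\infty(U).
\end{equation}
We call $u$ \emph{Osgood continuous} if near each point there is a non-decreasing $M:[1,\infty)\to[1,\infty)$ with $\int_1^\infty dk/M(k)=\infty$ such that
\begin{equation}\label{eq:modulus}
|u(x)-u(y)|\le e^{-k}\quad\text{whenever }k\ge1\text{ and }|x-y|\le e^{-M(k)}.
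\end{equation}
H\"older continuity is the case $M(k)=Ck$. By Cauchy condensation, the integral still diverges if $M(k)$ is replaced by $C(M(k+1)+k)$. So the notion is unaffected by changing coordinates or adding smooth functions.

\begin{theorem}\label{thm:local}
Let $u$ be an Osgood continuous psh solution of \eqref{eq:local}, and let $S$ be the complement of the largest open set on which $u$ is smooth. If $\psi$ is strictly psh, then $(\psi-u)|_S$ has no finite local maximum. In particular, if $U$ is bounded and $u$ tends to $0$ at $\partial U$, then $u$ is smooth.
\end{theorem}

Wang and Wang \cite{WW26} showed that the last assertion fails for merely continuous solutions. Without a barrier $\psi$, smoothness is known for $u\in C^{1,\alpha}$ with $\alpha>1-2/n$ \cite{DHHLSZ}, following \cite{BD11,LLZ18}. Hu and Sheng \cite{HS26} treat solutions with a quadratic lower bound on a large ball. Both \cite{DHHLSZ} and \cite{HS26} estimate the difference between $u$ and its averages, and our Lemma \ref{lem:two} is a two-scale comparison of the kind used in \cite{DHHLSZ}. We estimate instead the Kiselman--Legendre transform of $u$, which turns out to be almost a subsolution. It measures the \emph{logarithm} of the Laplacian, and this is what makes a weak modulus of continuity sufficient.

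\paragraph{Organization of the paper.}
Section \ref{sec:local} proves Theorem \ref{thm:local}. Section \ref{sec:global} obtains a modulus of continuity for \eqref{eq:MA} and deduces Theorem \ref{thm:main} and Corollary \ref{cor:holder}. Section \ref{sec:ex} proves Theorem \ref{thm:sharp}.

\section{The singular set of a local solution}\label{sec:local}

In this section $u$ is a continuous psh solution of \eqref{eq:local} near the closed ball $\bar B_3$. Constants may depend on $u$, $\lambda$ and $h$. Fix a smooth radial probability measure $\mu$, supported in $\bar B_1$, with positive density in $B_1$. Put $g_t(z)=\int g(z+t\zeta)\,d\mu(\zeta)$.

We use the mixed Monge--Amp\`ere inequality \cite[Proposition 1.11]{BEGZ10}: if $(\ddbar u_j)^n\ge f_j\beta^n$ for all $j$, then $\bigwedge_j\ddbar u_j\ge(f_1\cdots f_n)^{1/n}\beta^n$. It gives $\ddbar u\wedge\beta'^{\,n-1}\ge F^{1/n}\beta^n$ for every constant K\"ahler form $\beta'$ with $\beta'^n=\beta^n$. Convolving, minimizing over $\beta'$ and applying Jensen's inequality, we get
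\begin{equation}\label{eq:moll}
\log\det\big((u_t)_{j\bar k}\big)\ge(\log F)_t .
\end{equation}

\subsection{The Kiselman--Legendre transform}

For $0<\delta<1/2$ define on $B_2$ the following variant of Kiselman's transform \cite{Ki78}:
\[
v_\delta=\inf_{0<t\le\delta}\Big(u_t+t^2+\delta^2\log\frac\delta t\Big),\qquad
w_\delta=\frac{v_\delta-u}{\delta^2}.
\]
Since $u_t\ge u$ and $x^2-\log x\ge1/2$, we have $w_\delta\ge1/2$.

\begin{lemma}\label{lem:sub}
The function $v_\delta$ is smooth and psh, and $\det\big((v_\delta)_{j\bar k}\big)\ge Fe^{-C\delta^2w_\delta}$.
\end{lemma}

\begin{proof}
The function $V(z,\tau)=\int u(z+e^\tau\zeta)\,d\mu(\zeta)$ is smooth and psh, and it does not depend on $\operatorname{Im}\tau$. We are minimizing $\tilde V=V+|e^\tau|^2+\delta^2(\log\delta-\operatorname{Re}\tau)$ in $\operatorname{Re}\tau$. This function has positive second derivative in $\operatorname{Re}\tau$, tends to $+\infty$ at $-\infty$, and has positive derivative at $\log\delta$. So the minimizer $t=t(z)\in(0,\delta)$ is unique and smooth, and
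\[
(v_\delta)_{j\bar k}=\tilde V_{j\bar k}-\tilde V_{j\bar\tau}\tilde V_{\tau\bar k}/\tilde V_{\tau\bar\tau}.
\]
Fix $z$. By this formula there is a complex linear form $a$ such that the Levi form of $v_\delta$ on $\xi$ equals that of $\tilde V$ on $(\xi,a(\xi))$. Hence it dominates $Q(\xi)$, the Levi form of $V$ at $(z,\log t)$ on $(\xi,a(\xi))$.

If $u$ is smooth, with Levi form $\mathcal L_u$, then
\[
Q(\xi)=\int\mathcal L_u(z+t\zeta)\big(\xi+t\,a(\xi)\zeta\big)\,d\mu(\zeta).
\]
The linear map $\xi\mapsto\xi+t\,a(\xi)\zeta$ has determinant $1+t\,a(\zeta)$. Concavity of $\log\det$ gives
\[
\log\det Q\ge\int\log\det(u_{j\bar k})(z+t\zeta)\,d\mu+\int\log|1+t\,a(\zeta)|^2\,d\mu .
\]
The last integral is non-negative by the submean inequality. For general $u$, apply this to $u_r$ with $t$ and $a$ fixed, use \eqref{eq:moll}, and let $r\to0$. We obtain $\log\det Q\ge\lambda u_t(z)+h_t(z)$. Finally, $0\le u_t-u\le\delta^2w_\delta$ at $z$, and $|h_t-h|\le C\delta^2\le2C\delta^2w_\delta$.
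\end{proof}

\begin{lemma}\label{lem:basic}
There are constants $C,C_0\ge1$ such that the following hold.

\noindent(i) If $\delta'\le\delta$, then $w_{\delta'}\le(\delta/\delta')^2w_\delta$.

\noindent(ii) For every $\Lambda>0$, the set $\{w_\delta\ge\Lambda\}\subset B_2$ has volume at most $Ce^{-\Lambda}$.

\noindent(iii) Let $\Lambda\ge1$ and $t=\delta e^{-\Lambda}/2$. At every point where $w_\delta\le\Lambda$,
\[
0\le u_t-u\le\Lambda\delta^2,\qquad \Delta u_t\le e^{C_0\Lambda},\qquad \ddbar u_t\ge e^{-C_0\Lambda}\beta .
\]
\end{lemma}

\begin{proof}
(i) Testing $v_{\delta'}(z)$ with $\min(t(z),\delta')$ gives $v_{\delta'}\le v_\delta$.

(ii) We may assume $\Lambda\ge4$. With $t=\delta e^{-\Lambda/2}$ we have $w_\delta\le\delta^{-2}(u_t-u)+1+\Lambda/2$. So $w_\delta\ge\Lambda$ implies $u_t-u\ge\delta^2$. By Jensen's formula, $\int_{B_2}(u_t-u)\le Ct^2$.

(iii) We have $t(z)\ge\delta e^{-\Lambda}=2t$, hence $u_{2t}(z)-u(z)\le\Lambda\delta^2$. Let $m(r)$ be the mean of $u-u(z)$ on $\partial B(z,r)$. It is non-negative and non-decreasing. Moving the Laplacian onto the radial kernel gives
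\[
\Delta u_t(z)\le Ct^{-2}m(t)\le C't^{-2}(u_{2t}-u)(z)\le4C'\Lambda e^{2\Lambda}.
\]
The lower bound for $\ddbar u_t$ follows, because its determinant is bounded below by \eqref{eq:moll}.
\end{proof}

\begin{lemma}\label{lem:max}
Let $D\Subset B_2$ be open, and let $\psi\in C(\bar D)$ be psh in $D$. Assume that $0<\Lambda\le w_\delta\le A$ on $D$ and that $A\delta^2\le1/2$. Then $g=(1-A\delta^2)w_\delta+A(\psi-u)$ satisfies
\[
\sup_Dg\le\max_{\partial D}g+CAe^{-\Lambda/2n}.
\]
\end{lemma}

\begin{proof}
By \cite{CP92} there is a continuous psh function $\varphi$ on $\bar B_3$, zero on the boundary, with $(\ddbar\varphi)^n=\mathbf 1_D\beta^n$ and $|\varphi|\le C\,\mathrm{Vol}(D)^{1/2n}$. By Lemma \ref{lem:basic}(ii), $|\varphi|\le Ce^{-\Lambda/2n}$.

Put $\kappa=A\delta^2$ and $\tilde v=(1-\kappa)v_\delta+\kappa\psi+C_1\kappa\varphi$. For $C_1$ large, Lemma \ref{lem:sub} and the mixed inequality give on $D$
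\[
(\ddbar\tilde v)^n\ge\big((1-\kappa)e^{-C\kappa}F^{1/n}+C_1\kappa\big)^n\beta^n\ge F\beta^n .
\]
By the Bedford--Taylor comparison principle, $\tilde v-u=\delta^2(g+C_1A\varphi)$ attains its maximum on $\partial D$.
\end{proof}

\subsection{Regularity from a single scale}

\begin{lemma}\label{lem:two}
After enlarging $C_0$, the following holds. Let $\Lambda,W\ge1$ and $r\le1$. Suppose that $w_\delta\le\Lambda$ and $w_{\delta'}\le W$ on $B(z,r)\Subset B_2$. Put $A=We^{C_0\Lambda}r^{-2}$. If $A\delta'^2\le1/2$, then
\[
w_{\delta'}(z)\le2A\Lambda\delta^2+C_0\log(2A).
\]
\end{lemma}

\begin{proof}
With $t$ as in Lemma \ref{lem:basic}(iii), the function $\psi=u_t-e^{-C_0\Lambda}|\cdot-z|^2$ is psh on $B(z,r)$. Put $\Lambda'=2n\log(2A)$ and $D=B(z,r)\cap\{w_{\delta'}>\Lambda'\}$. We may assume that $z\in D$. Apply Lemma \ref{lem:max} at scale $\delta'$. On $\partial D\cap B(z,r)$ we have $g\le\Lambda'+A\Lambda\delta^2$. On $\partial D\cap\partial B(z,r)$ we have $g\le W+A\Lambda\delta^2-Ae^{-C_0\Lambda}r^2=A\Lambda\delta^2$. Hence $\frac12w_{\delta'}(z)\le g(z)\le\Lambda'+A\Lambda\delta^2+C$.
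\end{proof}

Fix $\vep=1/(C_0+3)$ and $K=16(C_0+1)/\vep$. We say that $z$ is \emph{$\delta$-good} if $B(z,\delta^\vep)\Subset B_2$ and $w_\delta\le\vep\log(1/\delta)$ on this ball.

\begin{prop}\label{prop:good}
There is $\delta_0>0$ such that, if $\delta\le\delta_0$ and $z$ is $\delta$-good, then:

\noindent(i) $w_{\delta^K}\le\frac\vep4\log(1/\delta^K)$ on $B(z,\delta^\vep/2)$, so every point of $B(z,\delta^\vep/4)$ is $\delta^K$-good;

\noindent(ii) $u$ is smooth near $z$.
\end{prop}

\begin{proof}
(i) Put $\ell=\log(1/\delta)$ and $r=\delta^\vep/(4K\ell)$. We claim that
\[
w_{2^{-i}\delta}\le(C_0+1)\ell\quad\text{on }B(z,\delta^\vep-ir),\qquad 0\le i\le2K\ell .
\]
This holds for $i=0$. If it holds for $i$, then Lemma \ref{lem:basic}(i) allows us to apply Lemma \ref{lem:two} at each point of the next ball, with $\delta'=2^{-i-1}\delta$, $\Lambda=\vep\ell$ and $W=4(C_0+1)\ell$. For $\delta$ small,
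\[
A=W(4K\ell)^2\delta^{-(C_0+2)\vep}\le1/\delta .
\]
So $w_{\delta'}\le2\ell\delta+C_0(\ell+\log2)\le(C_0+1)\ell$ on that ball, and the claim follows. Now take the largest $i$ with $2^{-i}\delta\ge\delta^K$. By Lemma \ref{lem:basic}(i), $w_{\delta^K}\le4(C_0+1)\ell=\vep K\ell/4$ on $B(z,\delta^\vep/2)$.

(ii) Put $\delta_j=\delta^{K^j}$ and $\ell_j=K^j\ell$. By (i) and induction, $w_{\delta_j}\le\vep\ell_j$ on $B(z,\delta^\vep/4)$ for all $j$. Fix $j_0$ so large that the radii $R_j=\delta^\vep/8+\sum_{j_0\le i<j}\delta_i^\vep$ stay below $\delta^\vep/4$. For $j_0\le j\le J$ put
\[
W_j=1+\sup_{B(z,R_j)}w_{\delta_J}\le1+\ell_J .
\]
For $j<J$, apply Lemma \ref{lem:two} to the scales $\delta_j$ and $\delta_J$, with $\Lambda=\vep\ell_j$, $r=\delta_j^\vep$ and $W=W_{j+1}$. Here $A\le W_{j+1}/\delta_j$, so $A\delta_J^2\le(1+\ell_J)\delta_J\le1/2$. For $j_0$ large we get
\[
W_j\le1+2\ell_j\delta_jW_{j+1}+C_0\log(2W_{j+1})+C_0\ell_j\le\frac{W_{j+1}}{2K}+C\ell_j .
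\]
Iteration gives $W_{j_0}\le2C\ell_{j_0}+(2K)^{j_0-J}(1+\ell_J)$, which is bounded independently of $J$.

Letting $J\to\infty$ in Lemma \ref{lem:basic}(iii), we see that $\Delta u$ is bounded near $z$. Thus $u$ and $F$ are $C^{1,\alpha}$ there for all $\alpha<1$. A weak solution with bounded Laplacian and positive H\"older density is $C^{2,\alpha}$ \cite{Wa12} (see also \cite{LLZ18}). Schauder estimates then give smoothness.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Suppose that $(\psi-u)|_S$ has a finite local maximum at $0$. Subtract a small multiple of $|z|^2$ from $\psi$ and dilate the coordinates. Then $\psi$ is psh near $\bar B_3\subset U$, and $\psi(0)-u(0)$ is strictly larger than the supremum of $\psi-u$ on $S\cap\partial B_1$. Since $\psi_r\searrow\psi$ and $S\cap\partial B_1$ is compact, this remains true for $\psi_r$ with $r$ small. So we may assume that $\psi$ is smooth. After adding a constant, $\eta=\psi-u$ satisfies
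\[
\eta(0)\ge\sigma,\qquad \eta<0\ \text{ on }S\cap\partial B_1,
\]
for some $\sigma\in(0,1]$. We may also assume that \eqref{eq:modulus} holds on $\bar B_3$ for both $u$ and $\eta$, with $M(k)\ge k$.

Take $\delta_0$ small and put $\delta_j=\delta_0^{K^j}$, $\ell_j=\log(1/\delta_j)$ and $M_j=M(2\ell_j)$. Testing $v_{\delta_j}$ with $t=e^{-M_j}$ gives
\[
w_{\delta_j}\le2+M_j-\ell_j\le M_j .
\]
Since $M$ is monotone and $\int dk/M=\infty$, we have $\sum_j\ell_j/M_j=\infty$.

Let $S_j$ be the set of points of $\bar B_1$ that are not $\delta_j$-good. By Proposition \ref{prop:good}, these sets decrease and contain $S\cap\bar B_1$. Hence the numbers $\eta_j=\sup_{S_j}\eta$ are non-increasing and at least $\sigma$. Off $S$ the functions $w_\delta$ are locally bounded, uniformly for small $\delta$. So each compact subset of $\bar B_1\setminus S$ misses $S_j$ for $j$ large. In particular there is $r_0<1$ such that $\eta<0$ on $S_j\setminus B_{r_0}$ for $j$ large.

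\medskip\noindent\emph{Step 1: the gain at one scale.} Let $o_j$ be the largest oscillation of $\eta$ between points at distance at most $\delta_j^\vep$. We claim that, for large $j$ with $M_j\le\ell_j^3$,
\begin{equation}\label{eq:gain}
\eta_j\le\eta_{j-1}-\frac{\vep\sigma}4\,\frac{\ell_j}{M_j}+C\delta_j^{\vep/8n}+o_j .
\end{equation}
Apply Lemma \ref{lem:max} at scale $\delta_j$, with $A=M_j/\sigma$, $\Lambda=\vep\ell_j/4$ and $D=B_1\cap\{w_{\delta_j}>\Lambda\}$. By Proposition \ref{prop:good}(i), $D\subset S_{j-1}$. So $g\le\Lambda+A\eta_{j-1}$ on $\partial D\cap B_1$. On $\partial D\cap\partial B_1$ we have $\eta\le0$, so $g\le M_j\le A\eta_{j-1}$. Therefore every $y\in B_1$ with $w_{\delta_j}(y)>\vep\ell_j$ satisfies
\[
\tfrac12\vep\ell_j+A\eta(y)\le\tfrac14\vep\ell_j+A\eta_{j-1}+CA\delta_j^{\vep/8n}.
\]
A point of $S_j$ with $\eta\ge0$ lies in $B_{r_0}$, so it is within $\delta_j^\vep$ of such a $y$. This proves \eqref{eq:gain}.

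\medskip\noindent\emph{Step 2: choice of scales.} Group the indices $j$ according to the integer $\nu$ with $2^\nu\le M_j<2^{\nu+1}$. Each group is finite, and the sum of $\ell_j/M_j$ over it is at most four times its last term. Keep only the last index of each group, and only the groups with $\nu$ of a suitable parity. We obtain $j(1)<j(2)<\cdots$ with
\[
M_{j(i+1)}\ge2M_{j(i)},\qquad \sum_i\ell_{j(i)}/M_{j(i)}=\infty .
\]
The sum still diverges over $I=\{i:\ell_{j(i)}/M_{j(i)}\ge i^{-2}\}$. Note that $\ell_{j(i)}\ge i$. For large $i\in I$ we thus have $M_{j(i)}\le\ell_{j(i)}^3$ and, with $i'=\lceil i/2\rceil$,
\[
\vep\ell_{j(i)}\ge\vep i^{-2}M_{j(i)}\ge M_{j(i')}.
\]
By \eqref{eq:modulus}, $o_{j(i)}\le e^{-2\ell_{j(i')}}\le e^{-i}$. Summing \eqref{eq:gain} over $j=j(i)$, $i\in I$, gives $\eta_j\to-\infty$. This contradicts $\eta_j\ge\sigma$.

For the last assertion, note that $u<0$ in $U$. If $S$ were non-empty, then $a|z|^2-u$ would attain a maximum on $S$ for small $a>0$. \qed

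\section{Smoothness of solutions with prescribed singularity}\label{sec:global}

\subsection{Regularization and stability}

For quasi-psh $v$ put $v^t(x)=\sup_{B(x,t)}v$ and
\[
\Kc_{c,\delta}v=\inf_{0<t\le\delta}\Big(v^t+c\log\frac\delta t\Big).
\]
We normalize Lelong numbers by $\nu(v,x)=\lim_{t\to0}v^t(x)/\log t$. By Siu's theorem \cite{Siu74}, the sets $\{\nu(v,\cdot)\ge c\}$ are analytic for $c>0$. In particular $\nu(v,\cdot)$ takes countably many values. The next lemma is a form of the Kiselman--Demailly regularization \cite{Ki78,De92}.

\begin{lemma}\label{lem:reg}
There are $c_0,C>0$, depending only on $X,\omega,\theta$, with the following property. For $0<\delta\le c\le c_0$ and $v\in\psh(X,\theta)$ there is $v_{c,\delta}\in\psh(X,\theta+Cc\omega)$ with
\[
\Kc_{c,\delta}v-Cc\le v_{c,\delta}\le\Kc_{c,\delta}v .
\]
If $c$ is not a Lelong number of $v$, then $e^{v_{c,\delta}}$ is continuous and vanishes exactly on $\{\nu(v,\cdot)\ge c\}$. Moreover, $\|v^\delta-v\|_{L^1}\le C_v\sqrt\delta$.
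\end{lemma}

\begin{proof}
Choose finitely many coordinate balls $U_i'\Subset U_i$ such that the $U_i'$ cover $X$, with $\theta=\ddbar p_i$ near $\bar U_i$. Put $G(z,s)=\sup_{|y-z|\le e^s}(v+p_i)(y)$ and
\[
v_i(z)=\inf_{s<\log\delta}\big(G(z,s)+c(\log\delta-s)\big)-p_i(z).
\]
By Kiselman's minimum principle, $v_i$ is $\theta$-psh near $\bar U_i$. Coordinate balls and geodesic balls are comparable, and $\delta\le c$. Hence $v_i$ and $\Kc_{c,\delta}v$ differ by at most $C_1c$. Take smooth $\tau_i:X\to[-1,0]$ equal to $0$ on $U_i'$ and to $-1$ near $X\setminus U_i$, and set
\[
v_{c,\delta}(x)=\max_{i:\,x\in U_i}\big(v_i(x)+3C_1c\,\tau_i(x)\big)-C_1c .
\]
Near $\partial U_i$ the $i$-th term does not affect the maximum. This proves the first assertion.

The function $G$ is continuous, and convex in $s$ with slope $\nu(v,z)$ at $-\infty$. If $\nu(v,z_0)>c$, then $v_i(z_0)=-\infty$. If $\nu(v,z_0)<c$, some chord of $G(z,\cdot)$ has slope less than $c$ for all $z$ near $z_0$. The infimum can then be taken over a fixed compact interval, so $v_i$ is finite and continuous near $z_0$.

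Finally, let $V\le0$ be psh in a chart, and let $\bar V_r$ be its mean over balls of radius $r$. The submean inequality gives $\sup_{B(z,\delta)}V\le(r/(r+\delta))^{2n}\,\bar V_r(z)$. So the $L^1$ norm in question is $O(\delta/r+r^2)$, and we take $r=\sqrt\delta$.
\end{proof}

We need three results of \cite{DDL18} for a model potential $\phi$ with positive mass and small unbounded locus. Let $u,v\in[\phi]$.
\begin{itemize}
\item Comparison (Corollary 3.6): $\int_{\{u<v\}}\theta_v^n\le\int_{\{u<v\}}\theta_u^n$.
\item Domination (Proposition 3.11): if $\theta_u^n(\{u<v\})=0$, then $u\ge v$.
\item The uniform estimate (Theorem 4.32): if $\sup_Xu=0$, then $\sup|u-\phi|$ is bounded in terms of the $L^q$ norm of the density of $\theta_u^n$, for any $q>1$.
\end{itemize}
They imply a relative form of the stability estimate of \cite{GZ12}. The argument by an auxiliary equation is known; see for instance \cite[\S3]{Da26}.

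\begin{lemma}\label{lem:stab}
Let $\phi$ be as above, and let $u\in[\phi]$ satisfy $\theta_u^n=g\omega^n$ with $g\in L^p$. Given $C_1$, there are $C>0$ and $\gamma\in(0,1)$ such that $v-u\le C\|v-u\|_{L^1}^\gamma$ for all $v\in\psh(X,\theta)$ with $u\le v\le u+C_1$.
\end{lemma}

\begin{proof}
We may assume $v\ne u$. Fix $q\in(1,p)$, and put $s=\|v-u\|_{L^1}^{1/2}$ and $E=\{v>u+s\}$. Then $\mathrm{Vol}(E)\le s$, so $N:=\|\mathbf 1_Eg\|_{L^q}\le Cs^{1/q-1/p}$. If $N=0$, domination gives $v\le u+s$. Otherwise solve
\[
\theta_\varphi^n=\big(b\,\mathbf 1_Eg/N+b'\big)\omega^n,\qquad\varphi\in[\phi],
\]
where $b>0$ is a fixed small constant and $b'\ge0$ adjusts the mass. By the uniform estimate we can arrange $u-C\le\varphi\le u$.

Put $\kappa=(2N/b)^{1/n}$. If $\kappa\ge1$, then $v-u\le C_1\kappa$. If $\kappa<1$, put $v'=(1-\kappa)v+\kappa\varphi-s$. The set $\{u<v'\}$ lies in $E$, where $\theta_{v'}^n\ge2\theta_u^n$. By comparison it has $\theta_u^n$-measure zero, and by domination it is empty. In all cases $v-u\le s+C\kappa$.
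\end{proof}

\subsection{The modulus of continuity}

Let $\phi$ be $L$-tame, $u\in[\phi]$, and $x_0\in\Amp(\phi)\setminus Z$. Add a small multiple of $\rho$ and a constant to a potential given by the definition of $\Amp(\phi)$. We obtain $\psi\in\psh(X,\theta)$ and $a,b>0$ such that
\begin{equation}\label{eq:barrier}
\theta_\psi\ge a\omega,\qquad\psi\le u+b\rho,\qquad\psi\text{ is bounded near }x_0 .
\end{equation}
The following proof adapts the method of \cite{DDGHKZ}. The regularization of $u$ need not be more singular than $\phi$, so we cut it off at a finite level of $\rho$.

\begin{prop}\label{prop:mod}
Let $\phi$ be an $L$-tame model potential of positive mass, for any growth function $L$. Let $u\in[\phi]$ be such that $\theta_u^n$ has $L^p$ density. Near each $x_0\in\Amp(\phi)\setminus Z$, the function $u$ satisfies \eqref{eq:modulus} with
\[
M(k)=C\Big(k+\frac{L(Ce^k)}{Ce^k}\Big).
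\]
In particular, if \eqref{eq:osgood} holds, then $u$ is Osgood continuous there.
\end{prop}

\begin{proof}
For $R$ large put $c=1/L(R)\le1/R$, and let $0<\delta\le c$. Testing with $t=\min(\delta,e^{-L(R)})$ and using \eqref{eq:tame}, we get
\[
\Kc_{c,\delta}u\le u+C_1\quad\text{on }\{\rho\ge-R\},
\]
with $C_1$ independent of $R$ and $\delta$. Put $\kappa=A/R$ and $v=(1-\kappa)u_{c,\delta}+\kappa\psi$, with $\psi$ as in \eqref{eq:barrier}. If the constant $A$ is large, then $v$ is $\theta$-psh, and $v\le u+C_1-Ab\le u$ on $\{\rho=-R\}$. Hence
\[
\tilde v=\begin{cases}\max(u,v)&\text{on }\{\rho>-R\},\\ u&\text{elsewhere}\end{cases}
\]
is $\theta$-psh, and $u\le\tilde v\le\min(u+C_1,u^\delta)$.

Choose $\delta=c^{2/\gamma}$. Lemmas \ref{lem:reg} and \ref{lem:stab} give $\tilde v-u\le Cc$. On a fixed neighborhood of $x_0$ the function $u-\psi$ is bounded, so
\[
(1-\kappa)(u_{c,\delta}-u)=v-u+\kappa(u-\psi)\le C/R .
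\]
Thus for each $x$ in this neighborhood there is $t\le\delta$ with
\[
\big(u^t(x)-u(x)\big)+c\log(\delta/t)\le C_2/R .
\]
Both terms on the left are non-negative. So $u^t(x)\le u(x)+C_2/R$, and
\[
\log\frac1t\le\frac2\gamma\log L(R)+C_2\frac{L(R)}R\le C\Big(\log R+\frac{L(R)}R\Big).
\]
Now take $R=Ce^k$. The last assertion follows from the substitution $s=Ce^k$ and the remark after \eqref{eq:modulus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:mod}, $u$ is Osgood continuous on $X\setminus Z$. After adding a local potential of $\theta$, it solves an equation of the form \eqref{eq:local} there. Let $S\subset X\setminus Z$ be its singular set. Suppose that $x_0\in S$, and take $\psi$ as in \eqref{eq:barrier}. The function $\psi-u$ is upper semicontinuous on $X\setminus Z$, finite at $x_0$, and tends to $-\infty$ at $Z$. So it attains a finite maximum on $S$, contradicting Theorem \ref{thm:local}. Thus $u$ is smooth off $Z$, and the equation shows that $\theta_u>0$ there.
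\end{proof}

\subsection{Proof of Corollary \ref{cor:holder}}

By \cite[Theorem 3.12]{DDL18}, $\phi$ is a model potential, and it has positive mass. Let $\alpha$ be a H\"older exponent of $e^\chi$. Then $\{\chi=-\infty\}=\{\nu(\chi,\cdot)\ge\alpha\}$ is analytic. Testing with $t=ce^{\chi(x)/\alpha}$ at the remaining points gives
\begin{equation}\label{eq:chi}
\Kc_{c,c}\chi\le(1-c/\alpha)\chi+C\qquad(0<c<\alpha).
\end{equation}

\noindent\emph{Step 1: a continuous barrier.} A potential of positive mass dominates the potential of a K\"ahler current \cite[Proposition 3.6]{DX24}. Let $\psi_0\le\phi_0$ be any such potential, say $\theta_{\psi_0}\ge3a\omega$. Fix $b>0$ with $2b\,\ddbar\chi\ge-a\omega$. Apply Lemma \ref{lem:reg} to $\psi_0$ and the form $\theta-3a\omega$, with $c\le\alpha b$ small and not a Lelong number of $\psi_0$. By \eqref{eq:chi}, for a suitable $C$ the function $\psi=(\psi_0)_{c,c}+2b\chi-C$ satisfies
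\[
\theta_\psi\ge a\omega,\qquad\psi\le(1+b)\chi-1 .
\]
In particular $\psi\le\phi_0$. Moreover $e^\psi$ is continuous, and $\{\psi=-\infty\}$ is analytic and contained in $\{\psi_0=-\infty\}$. As $\psi_0$ varies, the Zariski open sets $\{\psi>-\infty\}$ therefore cover $\Amp(\phi_0)$ and are contained in it. So $\Amp(\phi_0)$ is Zariski open and non-empty.

\medskip\noindent\emph{Step 2: tameness.} Let $v_j=P_\theta(\phi_0+j,0)$. These potentials increase to $\phi$ almost everywhere, and $v_j\le\min(\chi+j,0)$. Fix $A\ge1/(\alpha b)$ so large that
\[
v'=(1-Ac)(v_j)_{c,c}+Ac\psi
\]
is $\theta$-psh for all $j$ and all $c\le c_1$, where $c_1$ is small. Since $(1-Ac)(1-c/\alpha)+Ac(1+b)\ge1$, \eqref{eq:chi} gives $v'\le\min(\chi+C_j,0)$. Hence $v'\le\phi$. As $(v_j)_{c,c}\le0$, it follows that
\[
\Kc_{c,c}v_j\le\phi-Ac\psi+Cc .
\]
Let $x$ be a point where $s=-\psi(x)$ is finite and $v_j(x)\to\phi(x)$. Take $c=c_1/s$. There are $t_j\le c$ with
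\[
v_j^{t_j}(x)+c\log(c/t_j)\le\phi(x)+C .
\]
For large $j$ this forces $\log(c/t_j)\le(C+1)/c$. So $t_j\ge e^{-A's}$, with $A'\ge1$ independent of $x$. Letting $j\to\infty$, we get $\phi\le\phi(x)+C$ on $B(x,e^{A'\psi(x)})$. This holds for almost every $x$. It extends to every $x$ with $\psi(x)>-\infty$, because $\phi$ is upper semicontinuous and $e^\psi$ is continuous.

Let $\rho_Y\le0$ be quasi-psh, with analytic singularities exactly along $Y$ and smooth elsewhere. Then $\phi$ is $L$-tame with respect to $\rho=\psi+\rho_Y$, for $L(s)=2A's$, and $X\setminus Z\subset\Amp(\phi)$. Theorem \ref{thm:main} gives smoothness on $\{\psi>-\infty\}\setminus Y$. Varying $\psi_0$ completes the proof. \qed

\section{Sharpness of the Osgood condition}\label{sec:ex}

Let $X$ and $\rho$ be as in Theorem \ref{thm:sharp}. Put $x=\log|z_1|^2$, $y=\log|z_2|^2$ and $G_0=\log(1+e^x)+\log(1+e^y)$, so that $\omega=\ddbar G_0$. Since $\omega_{\rho/2}\ge\omega/2$, any $\phi\in\psh(X,\omega)$ less singular than $\rho/2$ has positive mass, is locally bounded off $Z$, and satisfies $X\setminus Z\subset\Amp(\phi)$.

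\subsection{Proof of Theorem \ref{thm:sharp}(i)}

\noindent\emph{Step 1: a convex body.} Dividing $L$ by $L(1)$ strengthens tameness, so we may assume $L(1)=1$. For $k\ge0$ define $s_k$ by $L(s_k)=2^k$, and put $M_k=2^k/s_k$. This sequence is non-decreasing. We have $\sum(s_k-s_{k-1})2^{-k}\le\int ds/L<\infty$, so summation by parts gives $\sum1/M_k<\infty$. Set $m_k=\min_{i\le k}(3/2)^{k-i}M_i$. Then
\[
m_0=1,\qquad m_k\le M_k,\qquad m_k\le m_{k+1}\le\tfrac32m_k,\qquad\sum_k\frac1{m_k}<\infty .
\]
Put $p_k=2^{-k}$. Let $\gamma$ be the continuous function on $[0,1]$ with $\gamma(0)=0$ and slope $m_k/4$ on $[p_{k+1},p_k]$. It is concave and increasing, and $\frac14m_kp_k\le\gamma(p_k)\le\frac12m_kp_k$. We also have
\begin{equation}\label{eq:gamma}
s\gamma(p)\le1+pL(s)\qquad(s\ge1,\ 0\le p\le1).
\end{equation}
Indeed, it suffices to check this for $p=p_k$. If $s\le s_k$, use $\gamma(p_k)\le1/s_k$. If $s\ge s_k$, use $m_k\le L(s)/s$. Define
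\[
P=\{(q,p)\in[0,1]^2:\ q\ge\tfrac12-\gamma(p)\},\qquad H(x,y)=\max_{(q,p)\in P}(qx+py).
\]

\noindent\emph{Step 2: the model potential.} The function $\chi=H-G_0\le0$ extends to an $\omega$-psh function on $X$. It is less singular than $\rho/2$, because $P\supset[\frac12,1]\times[0,1]$. Let $\phi=P_\omega[\chi]$, a model potential. Each $P_\omega(\chi+j,0)+G_0$ is a convex function of $(x,y)$ lying below $H+j$ and below $G_0$. By convexity and the homogeneity of $H$, it lies below $H+G_0(0,0)$. Hence $[\phi]=[\chi]$.

For $x\le0$, replace $\log(1+e^x)$ in $G_0$ by its tangent line at $x=0$, and then subtract $G_0$. This gives a non-positive $\omega$-psh function of type $[\rho/2]$ which vanishes for $|z_1|\ge1$. It lies below $\phi$, so $\phi\equiv0$ on $\{|z_1|\ge1\}$.

We check \eqref{eq:tame} for $\chi$. Let $z'$ be within $e^{-L(s)}$ of $z$, where $s=-\rho(z)$. We may assume that $|z_1|$ is small, since otherwise $\chi(z)\ge-C$. Then $|x|\le s$ and $|x'-x|\le1$, and
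\[
H(x,y)=\tfrac x2+\max_{0\le p\le1}\big(\gamma(p)|x|+py\big).
\]
If $|z_2|\ge1/2$, then $\chi(z)\ge\frac x2+\gamma(1)|x|-C\ge\chi(z')-C'$. If $|z_2|\le1/2$, then $y'\le\max(y,-2L(s))+C$. By \eqref{eq:gamma}, $H(x,-2L(s))\le\frac x2+1\le H(x,y)+1$. Since $H$ is Lipschitz and non-decreasing in $y$, again $\chi(z')\le\chi(z)+C$. So $\phi$ is $L$-tame.

\medskip\noindent\emph{Step 3: the Legendre transform of the solution.} Let $u\in[\phi]$ solve $\omega_u^2=f\omega^2$ with $f$ constant. By uniqueness, $u$ is invariant under the compact torus. So $u+G_0=\Phi(x,y)$, with $\Phi$ convex and $\Phi-H$ bounded. The Legendre transform $\Psi$ of $\Phi$ is bounded on $P$ and infinite outside $P$.

Up to a constant, the real Monge--Amp\`ere measure of $\Phi$ is the push-forward of $f\omega^2$ to $\mathbb R^2$ (see \cite{BB13}, where the next argument is also used). Its density is therefore at most $Ce^{-|x|-|y|}$. Hence $\{|\nabla\Psi|>T\}$ has area at most $Ce^{-T/2}$, and $\|\nabla\Psi\|_{L^r(P)}\le Cr$. Morrey's inequality on the convex body $P$ has a uniform constant for $r\ge3$. Taking $r$ comparable to $\log(1/|a-a'|)$ gives
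\begin{equation}\label{eq:loglip}
|\Psi(a)-\Psi(a')|\le C|a-a'|\log\frac C{|a-a'|}\qquad(a,a'\in P).
\end{equation}

For $k\ge1$ put $q_k=\frac12-\frac12\gamma(p_k)$. The point $a_k=(q_k,p_k)$ is interior to $P$. Let $(x_k,y_k)$ be a subgradient of $\Psi$ at $a_k$. The points $(q_k,p_k/2)$ and $(q_k,1)$ lie in $P$. Testing the subgradient inequality at them, and using \eqref{eq:loglip}, we get
\[
-Ck\le y_k\le C .
\]
Since $q_{k+1}-q_k=\frac18m_k(p_k-p_{k+1})$, monotonicity of the subdifferential gives $x_{k+1}-x_k\ge8(y_{k+1}-y_k)/m_k$. Summation by parts yields
\[
\frac{x_N-x_1}8\ge\frac{y_N}{m_{N-1}}-\frac{y_1}{m_1}+\sum_{k=2}^{N-1}y_k\Big(\frac1{m_{k-1}}-\frac1{m_k}\Big)\ge-C\sum_{k\ge1}\frac1{m_k}.
\]
So there is $T>0$ with $x_k\ge-T$ for all $k$. This is the only place in this step where $\sum1/m_k<\infty$ is used.

\medskip\noindent\emph{Step 4: failure of H\"older continuity.} For $q\in[\frac12,1]$ the subgradient inequality now gives
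\[
\Psi(q,0)\ge\Psi(a_k)-T(q-q_k)-Cp_k .
\]
Put $\Psi_0=\Psi(\frac12,0)$. Letting $k\to\infty$, and separately taking $q=\frac12$, we get
\[
\Psi(q,0)\ge\Psi_0-T(q-\tfrac12),\qquad\Psi(a_k)\le\Psi_0+\tfrac T2\gamma(p_k)+Cp_k .
\]
Fix $x<-T$. By the first inequality, the value of $u+G_0$ at $(z_1,0)$ is
\[
\Phi(x,-\infty)=\max_{1/2\le q\le1}\big(qx-\Psi(q,0)\big)=\tfrac x2-\Psi_0 .
\]
By the second inequality and $\Phi(x,y)\ge q_kx+p_ky-\Psi(a_k)$,
\[
\Phi(x,y)-\Phi(x,-\infty)\ge p_k\Big(\tfrac18(|x|-T)m_k+y-C\Big).
\]
For $y=-\frac1{16}(|x|-T)m_k$ and $k$ large, the right side is at least $2^{-k}$. Since $m_k$ is monotone and $\sum1/m_k<\infty$, we have $m_k/k\to\infty$. So $u$ is not H\"older continuous at $(z_1,0)$ whenever $0<|z_1|<e^{-T/2}$.

Finally, replace $\Phi(x,y)$ by $\Phi(x-T-2,y)$. This amounts to pulling back $\omega_u$ by an automorphism of $X$. The singularity type is unchanged, the density remains smooth and positive, and the punctured disc now has radius $e>2$. \qed

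\begin{remark}
Take $L(s)=s(1+\log s)\log^2(e+\log s)$. By Proposition \ref{prop:mod}, the solution just constructed satisfies \eqref{eq:modulus} off $Z$ with $M(k)=Ck\log^2(e+k)$. By the proof of Theorem \ref{thm:main}, it violates the conclusion of Theorem \ref{thm:local}. That theorem does apply when $M(k)=Ck\log(e+k)$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:sharp}(ii)}

Let $(b_k)_{k\ge1}$ be dense in the unit disc, and put
\[
g(z_2)=\sum_{k\ge1}2^{-k}\log\frac{|z_2-b_k|^2}{2(1+|z_2|^2)},\qquad\chi=\tfrac12\max(g,\rho),\qquad\phi=P_\omega[\chi].
\]
Then $\phi$ is a model potential with $\phi\ge\rho/2$ and $\phi\ge g/2$. On the bidisc $\{|z_1|<1,\ |z_2-b_k|<1\}$ the function
\[
\Gamma_k=\tfrac12\max\big(\log|z_1|^2,\ 2^{-k}\log|z_2-b_k|^2\big)
\]
is maximal away from its pole and vanishes on the boundary. There the psh functions $P_\omega(\chi+j,0)+G_0$ are more singular than $\Gamma_k$, and they are bounded above by a constant $C$ independent of $j$ and $k$. Comparing with $(1-t)\Gamma_k+C$ and letting $t\to0$, we find that they lie below $\Gamma_k+C$. Hence $\phi\le\Gamma_k+C$.

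Consequently, for each $u\in[\phi]$ there is $C'$ such that, for all $k$ and all $|z_1|<1$,
\[
u(z_1,b_k)\le\log|z_1|+C',\qquad u\ge g/2-C'.
\]
Since the $b_k$ are dense, $u$ is discontinuous at every point of the unit bidisc where $g(z_2)>\log|z_1|^2+4C'$. These points form a set of positive volume. \qed

\begin{thebibliography}{DDGHKZ}
\small
\bibitem[BB13]{BB13} R. Berman, B. Berndtsson, Real Monge--Amp\`ere equations and K\"ahler--Ricci solitons on toric log Fano varieties, Ann. Fac. Sci. Toulouse Math. 22 (2013).
\bibitem[BD11]{BD11} Z. B\l ocki, S. Dinew, A local regularity of the complex Monge--Amp\`ere equation, Math. Ann. 351 (2011).
\bibitem[BEGZ10]{BEGZ10} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, Monge--Amp\`ere equations in big cohomology classes, Acta Math. 205 (2010).
\bibitem[CP92]{CP92} U. Cegrell, L. Persson, The Dirichlet problem for the complex Monge--Amp\`ere operator: stability in $L^2$, Michigan Math. J. 39 (1992).
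\bibitem[Da23]{Da23} Q.-T. Dang, Continuity of Monge--Amp\`ere potentials with prescribed singularities, arXiv:2304.06573.
\bibitem[Da26]{Da26} Q.-T. Dang, Regularity of solutions to Monge--Amp\`ere equations on compact Hermitian manifolds, arXiv:2603.25520.
\bibitem[DDL18]{DDL18} T. Darvas, E. Di Nezza, C. H. Lu, Monotonicity of non-pluripolar products and complex Monge--Amp\`ere equations with prescribed singularity, Anal. PDE 11 (2018); arXiv:1705.05796.
\bibitem[DDL21]{DDL21} T. Darvas, E. Di Nezza, C. H. Lu, Log-concavity of volume and complex Monge--Amp\`ere equations with prescribed singularity, Math. Ann. 379 (2021).
\bibitem[DX24]{DX24} T. Darvas, M. Xia, The volume of pseudoeffective line bundles and partial equilibrium, Geom. Topol. 28 (2024).
\bibitem[De92]{De92} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).
\bibitem[DDGHKZ]{DDGHKZ} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej, A. Zeriahi, H\"older continuous solutions to Monge--Amp\`ere equations, J. Eur. Math. Soc. 16 (2014).
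\bibitem[DHHLSZ]{DHHLSZ} J. Deng, J. Hu, L. Huang, J. Liu, L. Sheng, X. Zhang, An optimal interior $C^{2,\beta}$ estimate for the complex Monge--Amp\`ere equation, arXiv:2611.41865.
\bibitem[DL17]{DL17} E. Di Nezza, C. H. Lu, Complex Monge--Amp\`ere equations on quasi-projective varieties, J. Reine Angew. Math. 727 (2017).
\bibitem[GZ12]{GZ12} V. Guedj, A. Zeriahi, Stability of solutions to complex Monge--Amp\`ere equations in big cohomology classes, Math. Res. Lett. 19 (2012).
\bibitem[GM26]{GM26} R. Guyett, R. Mc Gowan, Regularity of solutions to complex Monge--Amp\`ere equations in big classes, arXiv:2611.23094.
\bibitem[HS26]{HS26} J. Hu, L. Sheng, Interior $C^2$ estimates and a Liouville theorem for the complex Monge--Amp\`ere equation under a quadratic lower bound, arXiv:2610.28375.
\bibitem[Ki78]{Ki78} C. O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, Invent. Math. 49 (1978).
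\bibitem[LLZ18]{LLZ18} C. Li, J. Li, X. Zhang, A $C^{2,\alpha}$ estimate of the complex Monge--Amp\`ere equation, J. Funct. Anal. 275 (2018).
\bibitem[PS14]{PS14} D. H. Phong, J. Sturm, On the singularities of the pluricomplex Green's function, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014.
\bibitem[RWN17]{RWN17} J. Ross, D. Witt Nystr\"om, Envelopes of positive metrics with prescribed singularities, Ann. Fac. Sci. Toulouse Math. 26 (2017).
\bibitem[Siu74]{Siu74} Y.-T. Siu, Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, Invent. Math. 27 (1974).
\bibitem[WW26]{WW26} J. Wang, W. Wang, Singular solutions to the complex Monge--Amp\`ere equation II, arXiv:2610.28606.
\bibitem[Wa12]{Wa12} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations, Math. Res. Lett. 19 (2012).
\end{thebibliography}

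\end{document}
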